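\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}

\title[The Perimeter of the Eden Model]{Surface Order and Sharp Perimeter
Asymptotics in the Eden Model and First-Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
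We prove that the boundary of the first-passage ball of radius $t$ in $\Z^d$
has size of order $t^{d-1}$, almost surely and at all large times. This holds
in every dimension $d\geq2$ for subcritical weights with an exponential moment,
with no assumption on the limit shape. In particular, the Eden cluster with $n$
cells has perimeter of order $n^{(d-1)/d}$, as conjectured. In the plane we
identify the constant: the perimeter divided by $\sqrt n$ converges almost
surely to twice the square root of the area of the limit shape. We also obtain
an analogue of Blackwell's renewal theorem for planar Eden growth, and the order
of the number of holes and of the Betti numbers in every dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Eden model~\cite{Eden} grows a cluster by attaching one cell at a time at a
uniformly chosen place on its boundary. In continuous time it is first-passage
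percolation with exponential weights, and Richardson~\cite{Richardson} showed
that the rescaled cluster approaches a convex body. Its perimeter has long been
expected to scale like the surface area of that body. Manin, Rold\'an, and
Schweinhart~\cite{MRS} record this conjecture and reduce the growth of the Betti
numbers to it. Bouch~\cite{Bouch} obtained a power saving over the trivial bound
for the expected perimeter. The closest earlier work is that of Damron, Hanson,
and Lam~\cite{DHL}, prompted by a question of Burdzy. For light-tailed weights
they bound the boundary at time $t$ by $at^{d-1}$ outside a set of times of
upper density $O(1/a)$. They also obtain $t^{d-1}(\log t)^C$ at all large times,
under the unproved hypothesis that the limit shape is uniformly curved. We
remove the exceptional times, the logarithm, and the hypothesis. For the planar
Eden model we also prove that the normalized perimeter converges.

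The difficulty is that the perimeter is the time derivative of the volume, and
a shape theorem cannot be differentiated. The known rates of
convergence~\cite{Kesten,Alexander} place the boundary in an annulus, which
gives only $t^{d-1/2+o(1)}$ at a prescribed time. Strict convexity and
differentiability of the planar exponential shape were recently
announced~\cite{OpenAI}. These properties do not imply uniform curvature, and we
do not use them. Even once the order is known, the perimeter could still
oscillate forever, with distant parts of the boundary advancing in step.

We exclude such oscillations with the idea that Dey~\cite{Dey} uses to select a
single hub in eigenvector preferential attachment. He first bootstraps crude
bounds to matching growth scales. He then shows that, during a lasting tie,
attachment noise would give a bounded squared statistic a drift of at least
$c/t$, which is not summable~\cite[Lemma~4.6 and Section~4.1]{Dey}. His
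statistic is a spectral imbalance. Ours is a forecast of the local perimeter,
and the role of $t$ is played by the time remaining until the forecast is
tested. The same harmonic sum underlies the planar fluctuation bounds of
Pemantle and Peres~\cite{PP} and Newman and Piza~\cite{NP}. Related arguments of
Mountford~\cite{Mountford} and of Ram\'irez and Varadhan~\cite{RV} exclude
periodic behavior in one-dimensional particle systems. Our matching scales come
from a separate multiscale argument, built on Kneser's inequality for parallel
sets~\cite{Kneser}.

\subsection{Model}

Fix $d\geq2$. In the \emph{bond model}, the nearest-neighbor edges of $\Z^d$
carry i.i.d.\ nonnegative weights $\tau$ with
\[
 \pr(\tau=0)<p_c(d),\qquad \E e^{a\tau}<\infty\ \text{ for some }a>0,
\]
where $p_c(d)$ is the bond percolation threshold. The time of a path is the sum
of its edge weights. In the \emph{site model}, the sites carry independent
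mean-one exponential weights. The time of a path is then the sum of the weights
of its sites other than the first.

In either model, let $T(x,y)$ be the infimum of the times of paths from $x$ to
$y$. For finite $A\subset\Z^d$, put $T(A,y)=\min_{a\in A}T(a,y)$ and
\[
 B^A(t)=\{y:T(A,y)\leq t\},\qquad B(t)=B^{\{0\}}(t),\qquad V(t)=\#B(t).
\]
We write $\partial B$ for the set of edges with exactly one endpoint in $B$.
This includes the boundaries of all holes. The time constant
\[
 \mu(x)=\lim_{k\to\infty}\frac{\E T(0,kx)}k=\inf_{k\geq1}\frac{\E T(0,kx)}k
\]
extends to a norm on $\R^d$; see~\cite[Chapter~2]{ADH}. In the site model,
positivity holds because the expected number of self-avoiding $k$-step paths
from $0$ with time at most $\eps k$ is at most $(2de\eps)^k$. The limit shape is
$K=\{\mu\leq1\}$. We denote its volume by $|K|$ and set $\kappa=d|K|$.

The two \emph{Eden models} are the site model and the bond model with mean-one
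exponential weights. In these, $B^A(t)$ is a Markov chain that adds $y\notin B$
to the current set $B$ at rate $q(y,B)$. In the bond version, $q(y,B)$ is the
number of neighbors of $y$ in $B$. In the site version, it is the indicator that
this number is positive. Put $q(y,B)=0$ for $y\in B$, and define
\[
 \per(B)=\sum_yq(y,B),\qquad P_t=\per(B(t)).
\]
Thus $\per$ is the edge perimeter in the bond version and the site perimeter in
the site version. In both, $\#\partial B/(2d)\leq\per(B)\leq\#\partial B$.

\subsection{Main result}

\begin{thm}\label{thm:main}
There are deterministic constants $0<c<C<\infty$ for which the following
statements hold with probability one.
\begin{enumerate}[label=\textup{\alph*)},leftmargin=2em,itemsep=1ex]
\item\label{main:a} \emph{(Surface order.)} For all sufficiently large $t$,
\[
 ct^{d-1}\leq\#\partial B(t)\leq Ct^{d-1}.
\]
\item\label{main:b} \emph{(Thin shells.)} For all sufficiently large $t$ and all
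$1\leq r\leq\sqrt t$,
\[
 \left|\frac{V(t+r)-V(t)}{r\,t^{d-1}}-\kappa\right|\leq Cr^{-1/21}.
\]
\item\label{main:c} \emph{(Planar perimeter law.)} In both Eden models on
$\Z^2$, as $t\to\infty$,
\[
 \frac{P_t}t\to2|K|,\qquad
 \frac{V(t+h)-V(t)}t\to2|K|h\quad\text{for every }h>0.
\]
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:scales} with $A=\{0\}$ and the Borel--Cantelli lemma give
part~\ref{main:b} and the upper bound in part~\ref{main:a}. In the same
way,~\eqref{eq:global} gives $V(t)\sim|K|t^d$. The lower bound in
part~\ref{main:a} then follows from the isoperimetric inequality
$\#\partial B\geq2d(\#B)^{(d-1)/d}$. Part~\ref{main:c} is
Theorem~\ref{thm:sharp}.
\end{proof}

The second limit in part~\ref{main:c} is an almost-sure Blackwell theorem for
the point set $\{T(0,x):x\in\Z^2\}$. It fails for integer-valued weights, so it
cannot follow from part~\ref{main:b} alone.

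\begin{rem}[Discrete time]
The Eden cluster with $n$ cells has perimeter of order $n^{(d-1)/d}$. In the
plane, its perimeter is asymptotic to $2\sqrt{|K|n}$.
Corollary~\ref{cor:topology} records these statements and their topological
consequences.
\end{rem}

We do not prove that $P_t/t^{d-1}$ converges when $d\geq3$, because the series
that diverges in Section~\ref{sec:noise} converges in those dimensions.
Heavy-tailed weights, for which part~\ref{main:a} can fail~\cite{DHL}, are also
not treated. No exponent in an error term is claimed to be optimal.

\subsection{Heuristics and proof strategy}

In an Eden model, $V$ increases at rate $P_t$. Formally differentiating
$V(t)\approx|K|t^d$ predicts $P_t\approx\kappa t^{d-1}$. The prediction could
fail through rare bursts or through persistent oscillations.

To exclude bursts, we restart the growth at time $t-G$. For a further time of
order $G$, the cluster follows the parallel sets $B(t-G)+\rho K$ up to distance
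$G^{5/6}$. The volume of these sets is almost concave in $\rho$ on intervals
much shorter than $G$. So if $G^{5/6}\ll r\ll R\ll G$, the growth rate over a
window of length $r$ is nearly at most the rate over the preceding window of
length $R$. It is also nearly at least the rate over the following one. The
relative losses are summable along the scales $r,r^{17/16},\ldots$, which lead
to a scale where the shape theorem is accurate enough.

To exclude oscillations, consider the normalized perimeter inside a square at a
future time. When time $\sigma$ remains, only attachments within distance
$O(\sigma)$ of the square affect its conditional expectation. In the plane these
occur at average rate $O(\sigma)$. If the expectation has time derivative
$\delta$, Cauchy--Schwarz forces a drift of order at least $\delta^2/\sigma$ on
the squared forecast. The forecast has bounded second moment, so $\delta$ must
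be small.

\subsection{Notation and probability conventions}

Distances are measured in the norm $\mu$. For finite nonempty $A\subset\Z^d$ and
$y\in\R^d$, write
\[
 D_A(y)=\min_{a\in A}\mu(y-a),\qquad v_A(\rho)=|\{y\in\R^d:D_A(y)\leq\rho\}|.
\]
Constants $c,C$ are deterministic and may change between occurrences. They
depend on the model, and on the parameter $L$ when one is present, but never on
the initial set. We use the same weights for all initial sets, so that
\begin{equation}\label{eq:additive}
 B^{A\cup A'}(t)=B^A(t)\cup B^{A'}(t).
\end{equation}
As in~\cite{Dey}, an eventual almost-sure bound enters a conditional estimate
only through an event determined at the conditioning time.

\subsection{Organization of the paper}

Section~\ref{sec:metric} compares the growth with parallel sets.
Section~\ref{sec:scales} iterates this comparison and obtains the matching
scales in every dimension. Section~\ref{sec:noise} contains the drift argument.
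Section~\ref{sec:sharp} derives the planar limits and the corollary.

\section{Metric and geometric estimates}\label{sec:metric}

For the bond model, the first lemma follows from the work of
Kesten~\cite{Kesten} and Alexander~\cite{Alexander}. We give a proof that also
covers the site model. Its second step adapts the convexification arguments
of~\cite{Alexander,Tessera}.

\begin{lem}[Approximation by the norm]\label{lem:norm}
For every $L\geq1$, all $n\geq1$, and all sites $x,y$ with $\mu(y-x)\leq Ln$,
\[
 \pr\big(|T(x,y)-\mu(y-x)|>n^{5/6}\big)\leq C\exp(-n^{1/20}).
\]
\end{lem}

\begin{proof}
The function $H(x)=\E T(0,x)$ is subadditive and satisfies $\mu\leq H\leq C\mu$.

\smallskip\noindent\textbf{Step 1: Concentration about the mean.}
We claim that, for every $L$,
\begin{equation}\label{eq:conc}
 \pr\big(|T(0,x)-H(x)|>n^{3/5}\big)\leq C\exp(-n^{1/20})
 \qquad\text{if }\mu(x)\leq Ln.
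\end{equation}
Under our assumptions on the bond model,~\cite[Theorem~1.1]{DHS} gives
\[
 \pr\Big(|T(0,x)-H(x)|\geq u\sqrt{\|x\|_1/\log\|x\|_1}\Big)\leq Ce^{-cu}
 \qquad(u\geq0,\ \|x\|_1>1).
\]
This implies~\eqref{eq:conc}, the case $\|x\|_1\leq1$ being immediate.

In the site model, write each weight as half the sum of two squared independent
standard Gaussians. Then $\sqrt{T(0,x)}$ is an infimum of $2^{-1/2}$-Lipschitz
functions of these Gaussians. Gaussian concentration gives
$\pr(|\sqrt{T(0,x)}-b|>u)\leq2e^{-u^2}$, where $b=\E\sqrt{T(0,x)}\leq C\sqrt n$.
In particular $|H(x)-b^2|\leq C$, and taking $u=cn^{1/10}$
proves~\eqref{eq:conc}.

Since $H\geq\mu$, it follows that all balls are almost surely finite. Hence
geodesics exist.

\smallskip\noindent\textbf{Step 2: Comparison of the mean with the norm.}
For large $m$, define
\[
 g_m(x)=\min\Big\{\sum_ya_yH(y):\ x=\sum_ya_yy,\ a_y\geq0\Big\},
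\]
where $y$ runs over sites with $\mu(y)\leq m$. This function is sublinear and at
least $\mu$. For each $k$ we have $g_m(x)\leq H(kx)/k$ once $m$ is large, so
$g_m\downarrow\mu$ on $\Z^d$. The linear program has an optimal solution with at
most $d$ nonzero coefficients. Rounding them down and using subadditivity gives
\begin{equation}\label{eq:round}
 H(x)\leq g_m(x)+Cm.
\end{equation}

Let $m'=m^{5/4}$ and $m<\mu(x)\leq m'$. Fix a large constant $L'$.
By~\eqref{eq:conc}, for large $m$ there is a configuration in which
$|T(y,z)-H(z-y)|\leq(m')^{3/5}=m^{3/4}$ for all sites $y,z\in L'm'K$. In this
configuration $T(0,x)\leq C\mu(x)$, so a geodesic from $0$ to $x$ stays in
$L'm'K$.

Cut this geodesic each time the displacement of the current piece reaches norm
$m/2$. Every displacement $y_i$ has norm at most $m$, and every piece but the
last takes time at least $m/4$. There are therefore at most $C\mu(x)/m$ pieces,
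and
\[
 g_m(x)\leq\sum_iH(y_i)\leq T(0,x)+C\mu(x)m^{-1/4}\leq(1+Cm^{-1/4})H(x).
\]
The resulting bound is trivial when $\mu(x)\leq m$. Sublinearity now gives
$g_m\leq(1+Cm^{-1/4})g_{m'}$. Iterating yields $g_m\leq(1+Cm^{-1/4})\mu$. With
$m=n^{4/5}$ in~\eqref{eq:round}, we get $0\leq H(x)-\mu(x)\leq Cn^{4/5}$ for
$\mu(x)\leq Ln$. Together with~\eqref{eq:conc}, this proves the lemma.
\end{proof}

Apply the lemma with $n=\mu(x)$ and sum over $x$. This gives
\begin{equation}\label{eq:speed}
 \sum_{x:\ \mu(x)\geq\sigma+2\sigma^{5/6}}\pr(T(0,x)\leq\sigma)
 \leq C\sigma^{-20}\qquad(\sigma\geq1).
\end{equation}
It also gives $\|V(\sigma)\|_2\leq\sum_x\pr(T(0,x)\leq\sigma)^{1/2}<\infty$.

The next statement is Kneser's inequality~\cite{Kneser}, for a general norm.

\begin{lem}[Parallel volume]\label{lem:kneser}
There is a nonincreasing function $\alpha\geq0$ such that
$v_A(\rho)=\int_0^\rho s^{d-1}\alpha(s)\,ds$. Consequently, with
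$v_A'(s)=s^{d-1}\alpha(s)$,
\[
 v_A'(\rho)\leq\frac{d\,v_A(\rho)}\rho,\qquad
 v_A'(\rho')\leq\Big(\frac{\rho'}\rho\Big)^{d-1}v_A'(\rho)
 \quad\text{for }0<\rho\leq\rho'.
\]
\end{lem}

\begin{proof}
Order $A$, and assign each $y\in\R^d$ to its first nearest point $a\in A$. If
$z$ lies on the segment from $a$ to $y$, then for every $a'\in A$,
\[
 \mu(z-a')-\mu(z-a)\geq\mu(y-a')-\mu(y-a).
\]
So $z$ is also assigned to $a$, and the region assigned to $a$ is star-shaped
about $a$. Compute the volume of each region in $\mu$-polar coordinates about
its center. The set of directions present at radius $s$ decreases with $s$.
Summing over $a$ gives the representation, and the two inequalities follow.
\end{proof}

Placing a unit cube around each site shows that
\begin{equation}\label{eq:lattice}
 v_A(\rho-C)\leq\#\{y\in\Z^d:D_A(y)\leq\rho\}\leq v_A(\rho+C).
\end{equation}

We now locate the places where the growth departs from parallel sets. For an
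integer $G\geq1$, a \emph{$G$-cell} is a set $Q=z+\{0,\ldots,G-1\}^d$ with
$z\in G\Z^d$. Put $\Lambda_Q=(z+[-L_0G,L_0G]^d)\cap\Z^d$. The constant $L_0$ is
chosen so that $\Lambda_Q$ contains every site within distance $6G$ of $Q$. A
superscript $+$ denotes a set together with its lattice neighbors. The
\emph{weights of $\Lambda_Q$} are those of the edges meeting $\Lambda_Q$, or of
the sites of $\Lambda_Q$, according to the model. Let $W_Q$ be their sum.

Fix a large constant $G_0\geq2$ and put $\eta=G^{5/6}$. Let $T_Q$ be the passage
time over paths inside $\Lambda_Q$. Call $Q$ \emph{regular} if $G\geq G_0$ and
\[
 |T_Q(x,y)-\mu(y-x)|\leq\eta
 \qquad\text{whenever }y\in Q\text{ and }\mu(y-x)\leq4G.
\]
Regularity depends only on the weights of $\Lambda_Q$. Suppose that
$|T(x,y)-\mu(y-x)|\leq\eta$ whenever $y\in Q$ and $\mu(y-x)\leq6G$. Then
geodesics to $y$ from within distance $4G$ stay within distance $5G$ of $y$, and
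$Q$ is regular if $G\geq G_0$. Lemma~\ref{lem:norm} therefore gives
\begin{equation}\label{eq:irregular}
 \pr(Q\text{ is irregular})\leq CG^{2d}\exp(-G^{1/20}).
\end{equation}
If $y$ lies in a regular cell, then
\begin{equation}\label{eq:regular}
 \begin{aligned}
 \mu(y-x)\leq4G&\ \Longrightarrow\ T(x,y)\leq\mu(y-x)+\eta,\\
 T(x,y)\leq2G&\ \Longrightarrow\ \mu(y-x)\leq T(x,y)+\eta.
 \end{aligned}
\end{equation}
For the second line, consider a path to $y$ that visits a site at distance more
than $3G$ from $y$. After its last such visit it takes time at least
$3G-\eta>2G$. Hence $T(x,y)\leq2G$ forces $\mu(y-x)\leq3G$ and
$T(x,y)=T_Q(x,y)$.

For the rest of this section and throughout Section~\ref{sec:scales}, fix a
finite nonempty initial set $A$. We abbreviate $f=T(A,\cdot)$, $B(t)=B^A(t)$,
and $V(t)=\#B^A(t)$. Put $\theta_Q=\min_{\Lambda_Q^+}f$. Then
$\theta_Q\leq f\leq\theta_Q+W_Q$ on $Q$. Define
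\[
 N_G(u)=\#\{\text{irregular $G$-cells }Q:\ \theta_Q\leq u+2G,\
 \theta_Q+W_Q>u\}.
\]
Every $1$-cell is irregular, so the outer endpoint of each edge of
$\partial B(u)$ is counted by $N_1(u)$. Thus
\begin{equation}\label{eq:per-N}
 \#\partial B(u)\leq2dN_1(u).
\end{equation}

\begin{lem}[Restarting the growth]\label{lem:restart}
Let $u\geq0$, $G\geq G_0$, and $v=v_{B(u)}$. For $2\eta\leq\rho\leq2G$,
\[
 v(\rho-2\eta)-G^dN_G(u)\leq V(u+\rho)\leq v(\rho+2\eta)+G^dN_G(u).
\]
\end{lem}

\begin{proof}
Write $D=D_{B(u)}$, and let $Q$ be the cell of a site $y$.

Suppose that $D(y)\leq\rho-\eta$ but $f(y)>u+\rho$. A nearest site $x\in B(u)$
has $T(x,y)>\rho\geq\mu(y-x)+\eta$, so $Q$ is irregular by~\eqref{eq:regular}.
Since $x\in\Lambda_Q$, we have $\theta_Q\leq u<f(y)\leq\theta_Q+W_Q$. Thus $Q$
is counted by $N_G(u)$.

Suppose instead that $f(y)\leq u+\rho$ but $D(y)>\rho+\eta+\mu(e_1)$. Let $x$ be
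the first site outside $B(u)$ on a geodesic from $A$ to $y$. Then
$T(x,y)=f(y)-f(x)<\rho$. As $x$ has a neighbor in $B(u)$, we also have
$\mu(y-x)>\rho+\eta$. Again $Q$ is irregular, and it is counted because
$u<f(y)\leq u+2G$.

So there are at most $G^dN_G(u)$ sites of either kind. The lemma follows
from~\eqref{eq:lattice} when $G_0$ is large.
\end{proof}

\section{Multiscale bootstrap and matching scales}\label{sec:scales}

Fix $L\geq1$. Let $n$ be a positive integer and assume $A\subset LnK$. Our
estimates will hold with probability at least $1-Cn^{-10}$, so we may take $n$
large. The first task is to show that irregular cells are rare on the moving
front. We bound their number in terms of the still unknown quantity
\[
 M(u)=\sqrt n+\max\{V(k)-V(k-1):k\in\Z,\ |k-u|\leq\sqrt n\}.
\]

\begin{lem}[Irregular cells on the front]\label{lem:front}
With probability at least $1-Cn^{-10}$,
\begin{align}
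 v_A(t-2n^{5/6})\leq V(t)&\leq v_A(t+2n^{5/6})
 &&\text{for }n/2\leq t\leq6n,\label{eq:global}\\
 G^dN_G(u)&\leq CG^{-10}M(u)
 &&\text{for }n/2\leq u\leq3n,\ 1\leq G\leq n.\label{eq:front}
\end{align}
\end{lem}

\begin{proof}
\textbf{Step 1: Global bounds.}
By Lemma~\ref{lem:norm}, we may assume $|T(a,y)-\mu(y-a)|\leq n^{5/6}$ whenever
$a\in A$ and $\mu(y-a)\leq7n$. With~\eqref{eq:lattice}, this
gives~\eqref{eq:global}. It also places every box $\Lambda_Q$ relevant
to~\eqref{eq:front} within distance $Cn$ of the origin.

By~\eqref{eq:irregular} and the exponential moment, we may further assume that
in this region every cell with $(\log n)^{40}<G\leq n$ is regular and every
weight is at most $(\log n)^2$. It remains to treat $G\leq(\log n)^{40}$. For
such $G$, put
\[
 \xi_Q=(W_Q+2G+1)\mathbf 1_{\{Q\text{ irregular}\}},\qquad
 p_j=\pr(\xi_Q>j).
\]
All relevant cells have $\xi_Q\leq J$, where $J=(\log n)^C$. By Cauchy--Schwarz
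and~\eqref{eq:irregular},
\begin{equation}\label{eq:pj}
 \sum_{j\geq0}p_j\leq\|W_Q+2G+2\|_2\,\pr(Q\text{ is irregular})^{1/2}
 \leq CG^{-d-10}.
\end{equation}

\smallskip\noindent\textbf{Step 2: Cells in order of discovery.}
Split the $G$-cells into a bounded number of classes, so that the sets
$\Lambda_Q^+$ within a class are disjoint. Fix a class. Run Dijkstra's algorithm
from $A$ with a deterministic rule for ties. It selects sites in nondecreasing
order of $f$. After selecting a site, it inspects only the weights of the steps
out of that site.

Say that $Q$ is discovered when a site of $\Lambda_Q^+$ is first selected. At
that moment no weight of $\Lambda_Q$ has been inspected, and we reveal all of
them. Given everything revealed earlier, they have their original law. The
variables $\xi_Q$ of the class, listed in order of discovery, are therefore
i.i.d.

For a fixed block of $m$ consecutive terms in this list, let $X$ count those
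exceeding $j$. Since $\E e^X\leq e^{2p_jm}$, we have
\[
 \pr\big(X>2p_jm+(\log n)^2\big)\leq e^{-(\log n)^2}.
\]
By a union bound, we may assume $X\leq2p_jm+(\log n)^2$ for all
$G\leq(\log n)^{40}$, all classes, all $j\leq J$, and all blocks among the first
$Cn^d$ terms. By~\eqref{eq:global}, these terms include every cell with
$\theta_Q\leq6n$.

\smallskip\noindent\textbf{Step 3: Summing over discovery times.}
Put $k_0=\lceil u+2G\rceil$. If $Q$ is counted by $N_G(u)$, then
$j=k_0-\lceil\theta_Q\rceil$ satisfies $0\leq j<\xi_Q\leq J$. Within a class,
the cells with $\lceil\theta_Q\rceil=k$ form a block. Its length is at most
$V(k)-V(k-1)$, because their disjoint sets $\Lambda_Q^+$ each contain a site
with $k-1<f\leq k$. For $k=k_0-j$ with $j\leq J$, this length is at most $M(u)$.
Hence
\[
 N_G(u)\leq CM(u)\sum_{j\geq0}p_j+C(J+1)(\log n)^2.
\]
For large $n$ we have $G^{d+10}(J+1)(\log n)^2\leq\sqrt n\leq M(u)$.
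Now~\eqref{eq:pj} gives~\eqref{eq:front}.
\end{proof}

Write $S_r(t)=(V(t+r)-V(t))/r$ for the growth rate over a window of length $r$.

\begin{lem}[Passing to a longer window]\label{lem:twoscale}
There is a constant $r_0$ with the following property. Let $r\geq r_0$,
$R=r^{17/16}$, $G=\lceil r^{9/8}\rceil$, and $t\geq G$. With $E=G^dN_G(t-G)$,
\[
 (1-Cr^{-1/16})S_R(t+r)-CE\leq S_r(t)\leq(1+Cr^{-1/16})S_R(t-R)+CE.
\]
\end{lem}

\begin{proof}
Put $\eps=r^{-1/16}$, so that $\eta/r$ and $R/G$ are both $O(\eps)$. Apply
Lemma~\ref{lem:restart} at $u=t-G$. With $\rho_0=G-2\eta$,
\begin{align*}
 rS_r(t)&\leq v(G+r+2\eta)-v(\rho_0)+2E
 \leq(1+C\eps)\,r\,v'(\rho_0)+2E,\\
 RS_R(t-R)&\geq v(\rho_0)-v(G-R+2\eta)-2E
 \geq(1-C\eps)\,R\,v'(\rho_0)-2E.
\end{align*}
The last inequality in each line comes from Lemma~\ref{lem:kneser}. Eliminating
$v'(\rho_0)$ gives the upper bound. Similarly, with $\rho_1=G+r-2\eta$,
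\begin{align*}
 rS_r(t)&\geq v(\rho_1)-v(G+2\eta)-2E
 \geq(1-C\eps)\,r\,v'(\rho_1)-2E,\\
 RS_R(t+r)&\leq v(G+r+R+2\eta)-v(\rho_1)+2E
 \leq(1+C\eps)\,R\,v'(\rho_1)+2E.
\end{align*}
Eliminating $v'(\rho_1)$ gives the lower bound.
\end{proof}

\begin{prop}[Matching scales]\label{prop:scales}
Let $A\subset LnK$ be a nonempty set of sites. With probability at least
$1-Cn^{-10}$, for all $t\in[n,2n]$ and all integers $1\leq G\leq n$,
\begin{equation}\label{eq:scales}
 \#\partial B(t)+S_1(t)+G^dN_G(t)\leq Cn^{d-1}.
\end{equation}
If $A=\{0\}$, then on the same event, for these $t$ and all
$1\leq r\leq\sqrt{2n}$,
\begin{equation}\label{eq:shell}
 |S_r(t)-\kappa t^{d-1}|\leq Cr^{-1/21}n^{d-1}.
\end{equation}
\end{prop}

\begin{proof}
We work on the event of Lemma~\ref{lem:front}.

\smallskip\noindent\textbf{Step 1: Iteration over scales.}
Let $t\in[3n/4,5n/2]$ and $r_0\leq r\leq\sqrt{2n}$. Apply
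Lemma~\ref{lem:twoscale} repeatedly, until the window length first reaches a
value $R_*\geq n^{6/7}$. Then $R_*\leq n^{51/56}$, and every $G$ used is at most
$2n^{27/28}$. For large $r_0$ the lengths at least double at each step. Hence
all windows start within $2R_*$ of $t$, and the relative errors sum to
$O(r^{-1/16})$.

By~\eqref{eq:front}, the additive error at length $r'$ is at most
$C(r')^{-10}M^*(t)$, where
\[
 M^*(t)=\sqrt n+\max\{V(k)-V(k-1):k\in\Z,\ |k-t|\leq n^{0.97}\}.
\]
We obtain times $t_\pm$ with $|t_\pm-t|\leq2R_*$ such that
\begin{equation}\label{eq:iterated}
 \begin{aligned}
 S_r(t)&\leq(1+Cr^{-1/16})S_{R_*}(t_-)+Cr^{-10}M^*(t),\\
 S_r(t)&\geq(1-Cr^{-1/16})S_{R_*}(t_+)-Cr^{-10}M^*(t).
 \end{aligned}
\end{equation}

\smallskip\noindent\textbf{Step 2: Closing the bootstrap.}
Since $v_A(7n)\leq Cn^d$, Lemma~\ref{lem:kneser} gives $v_A'\leq Cn^{d-1}$ on
$[n/4,7n]$. As $R_*\geq n^{5/6}$, it follows from~\eqref{eq:global} that
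$S_{R_*}(t_-)\leq Cn^{d-1}$. Fix $r\geq r_0$ so large that $Cr^{-9}\leq1/2$ for
the constant in~\eqref{eq:iterated}. For integers $k$ with
$k-1\in[3n/4,5n/2]$, we get
\[
 V(k)-V(k-1)\leq rS_r(k-1)\leq Cn^{d-1}+\tfrac12M^*(k-1).
\]
Start with $k\in[0.9n,2.1n]$ and iterate this inequality $\lceil\log_2n\rceil$
times. The indices move by $o(n)$ in total, so they stay in the permitted range.
At the last step, bound the increment by $V(3n)\leq Cn^d$. This proves
\[
 V(k)-V(k-1)\leq Cn^{d-1}\qquad(0.9n\leq k\leq2.1n).
\]
Thus $S_1(t)$, $M(t)$, and $M^*(t)$ are at most $Cn^{d-1}$ for $t\in[n,2n]$.
Now~\eqref{eq:front} and~\eqref{eq:per-N} give~\eqref{eq:scales}.

\smallskip\noindent\textbf{Step 3: The constant.}
If $A=\{0\}$, then $v_A(\rho)=|K|\rho^d$. By~\eqref{eq:global},
\[
 |S_{R_*}(t_\pm)-\kappa t^{d-1}|
 \leq Cn^{d-1}\Big(\frac{R_*}n+\frac{n^{5/6}}{R_*}\Big)\leq Cn^{d-1-1/42}.
\]
Insert this in~\eqref{eq:iterated} and use $n^{-1/42}\leq Cr^{-1/21}$. This
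gives~\eqref{eq:shell} for $r\geq r_0$. For $1\leq r<r_0$, it follows from
Step~2.
\end{proof}

\section{Attachment noise and the absence of oscillations}\label{sec:noise}

Throughout this section $d=2$, and the process is one of the two Eden models.
For a $w$-cell $Q$, define the local perimeter
\[
 \varphi_Q(B)=\sum_{y\in Q}q(y,B).
\]
It depends only on $B\cap Q^+$ and lies in $[0,4w^2]$. The matching scales
reduce this trivial bound to the correct order, whatever the initial set.

\begin{lem}[Local second moment]\label{lem:moment}
For every finite $A$, every $w$-cell $Q$, and every $s\geq w$,
\[
 \E\varphi_Q(B^A(s))^2\leq Cw^2.
\]
\end{lem}

\begin{proof}
By the Markov property, we may take $s=w$. Translate so that $0\in Q$. Choose a
constant $L$ such that sites outside $LwK$ are at distance at least $3w$ from
$Q^+$, and put $A'=A\cap LwK$. By~\eqref{eq:additive} and~\eqref{eq:speed}, the
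sets $B^A(w)$ and $B^{A'}(w)$ agree on $Q^+$ with probability at least
$1-Cw^{-10}$.

If $A'$ is empty, then $\varphi_Q(B^{A'}(w))=0$. Otherwise,
Proposition~\ref{prop:scales} with $n=w$ bounds this quantity by $Cw$ with
probability at least $1-Cw^{-10}$. On the exceptional events we use
$\varphi_Q\leq4w^2$.
\end{proof}

The next proposition is our version of the bounded-drift argument
of~\cite{Dey}.

\begin{prop}[Bounded drift]\label{prop:drift}
Let $A$ be finite, let $Q$ be a $w$-cell, and put $F_Q(s)=\E\varphi_Q(B^A(s))$.
For $s\geq2w$,
\[
 |F_Q'(s)|\leq\frac{Cw}{\sqrt{\log(s/w)}}+C.
\]
\end{prop}

\begin{proof}
Write $X_t=B^A(t)$. For a finite set $Y$, define
\[
 U_\sigma(Y)=\E\varphi_Q(B^Y(\sigma)),\qquad
 \nabla_xU(Y)=U(Y\cup\{x\})-U(Y),\qquad
 \cL U(Y)=\sum_xq(x,Y)\nabla_xU(Y).
\]

\smallskip\noindent\textbf{Step 1: The derivative can be read at any earlier
time.}
The chain is nonexplosive, and $\varphi_Q$ and $\cL\varphi_Q$ are bounded.
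Dynkin's formula and the backward equation give
\[
 \partial_\sigma U_\sigma(Y)=\E(\cL\varphi_Q)(B^Y(\sigma))=\cL U_\sigma(Y).
\]
By the Markov property, for every $\sigma\in[0,s]$,
\begin{equation}\label{eq:derivative}
 F_Q'(s)=\E\sum_xq(x,X_{s-\sigma})\nabla_xU_\sigma(X_{s-\sigma}).
\end{equation}

\smallskip\noindent\textbf{Step 2: The squared forecast has bounded total
drift.}
The forecast $Z_t=U_{s-t}(X_t)$, $0\leq t\leq s$, is a bounded martingale with
paths of finite variation. When time $\sigma$ remains, the expected drift of
$Z^2$ is
\[
 \Gamma(\sigma)=\E\sum_xq(x,X_{s-\sigma})
 \big(\nabla_xU_\sigma(X_{s-\sigma})\big)^2.
\]
Lemma~\ref{lem:moment} gives
\begin{equation}\label{eq:budget}
 \int_0^s\Gamma(\sigma)\,d\sigma=\E Z_s^2-Z_0^2\leq Cw^2.
\end{equation}

\smallskip\noindent\textbf{Step 3: Each dyadic interval contributes to the
drift.}
Let $w\leq\ell\leq s/2$, and let $I_\ell$ be the set of sites within distance
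$6\ell$ of $Q^+$. For $\sigma\leq2\ell$, additivity~\eqref{eq:additive} gives
\[
 |\nabla_xU_\sigma(Y)|\leq4w^2\sum_{y\in Q^+}\pr(T(x,y)\leq2\ell).
\]
By~\eqref{eq:speed}, the sites $x\notin I_\ell$ contribute at most
$Cw^4\ell^{-20}\leq C_0$ to~\eqref{eq:derivative} in absolute value, for a
constant $C_0$. Each site is attached at most once, so
\[
 \int_\ell^{2\ell}\E\sum_{x\in I_\ell}q(x,X_{s-\sigma})\,d\sigma
 \leq\#I_\ell\leq C\ell^2.
\]
The last bound is the essential use of $d=2$. Integrate~\eqref{eq:derivative}
over $[\ell,2\ell]$ and apply Cauchy--Schwarz:
\[
 \ell\big(|F_Q'(s)|-C_0\big)
 \leq(C\ell^2)^{1/2}\Big(\int_\ell^{2\ell}\Gamma(\sigma)\,d\sigma\Big)^{1/2}.
\]
Thus $\int_\ell^{2\ell}\Gamma\geq c(|F_Q'(s)|-C_0)_+^2$, uniformly in $\ell$.
The interval $[w,s]$ contains $\lfloor\log_2(s/w)\rfloor$ such intervals with
disjoint interiors. Summing over them and comparing with~\eqref{eq:budget}
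proves the proposition.
\end{proof}

We next sum over the cells near the predicted front. Write
$F^A(\sigma)=\E\per(B^A(\sigma))$.

\begin{lem}[Slow variation of the expected perimeter]\label{lem:slow}
There are constants $C,C_1$ with the following property. For each $h>0$ and all
sufficiently large integers $w$, put $s=\lceil w^{11/10}\rceil$. Then, for every
finite nonempty $A$ and every $\sigma\in[s,s+h]$,
\[
 |F^A(\sigma)-F^A(s)|
 \leq Ch\,\frac{v_A(s+C_1w)-v_A(s-C_1w)}{w\sqrt{\log w}}+\frac{\#\partial A}w.
\]
\end{lem}

\begin{proof}
Let $\cQ$ be the set of $w$-cells that contain a site $y$ with
$|D_A(y)-s|\leq w$. For a suitable $C_1$, the corresponding solid squares lie in
$\{|D_A-s|<C_1w\}$. Therefore
\[
 \#\cQ\leq w^{-2}\big(v_A(s+C_1w)-v_A(s-C_1w)\big).
\]
Proposition~\ref{prop:drift} gives $|F_Q'|\leq Cw/\sqrt{\log w}$ on $[s,s+h]$.
So the cells of $\cQ$ account for the first term.

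It remains to bound the sum of $\E q(y,B^A(\sigma))$ over sites with
$|D_A(y)-s|>w$. A site contributes only when it lies outside $B^A(\sigma)$ and
has a neighbor inside. Since $s^{5/6}=o(w)$, we may assume
$2(s+h)^{5/6}+h+\mu(e_1)\leq w$.

Suppose $y\notin A$ and $D_A(y)<s-w$. Lemma~\ref{lem:norm} gives
$\pr(y\notin B^A(\sigma))\leq C\exp(-s^{1/20})$. Every such $y$ is within
distance $Cs$ of an edge of $\partial A$, so there are at most
$Cs^2\#\partial A$ of them.

Suppose $D_A(y)>s+w$ and a neighbor $z$ of $y$ belongs to $B^A(\sigma)$. The
last site $a\in A$ on a geodesic to $z$ is an endpoint of an edge of
$\partial A$. It satisfies $T(a,z)\leq\sigma$ and
$\mu(z-a)\geq\sigma+2\sigma^{5/6}$. By~\eqref{eq:speed}, the expected number of
such pairs $(a,z)$ is at most $Cs^{-20}\#\partial A$.

For large $w$, the two cases together contribute between $0$ and
$\#\partial A/w$, at every $\sigma\in[s,s+h]$.
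\end{proof}

\section{Volume balance and the sharp limit}\label{sec:sharp}

We return to the notation $B(t)=B^{\{0\}}(t)$ and $V(t)=\#B(t)$. The following
lemma transfers the preceding estimate from expectations to sample paths.

\begin{lem}[Concentration over a fixed time]\label{lem:fourth}
In either planar Eden model, let $\Psi(B)$ be $\per(B)$ or $\#B$. For every
$\sigma>0$ there is $C_\sigma<\infty$ such that, for all finite nonempty $A$,
\[
 \E\big|\Psi(B^A(\sigma))-\E\Psi(B^A(\sigma))\big|^4
 \leq C_\sigma(\#\partial A)^2.
\]
\end{lem}

\begin{proof}
Put $U_t(Y)=\E\Psi(B^Y(t))$. Adding one site changes $\Psi$ by at most $4$.
By~\eqref{eq:additive}, we have $|\nabla_xU_t(Y)|\leq4\E V(\sigma)$ for
$t\leq\sigma$. Also, $t\mapsto U_t(Y)$ is locally Lipschitz. So the martingale
$U_{\sigma-t}(B^A(t))$ has finite variation, and its jumps are bounded by
$4\E V(\sigma)$.

The number $N$ of jumps is at most $\sum_a\#B^{\{a\}}(\sigma)$, where $a$ runs
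over the inner endpoints of $\partial A$. Hence
$\|N\|_2\leq\#\partial A\,\|V(\sigma)\|_2$. The Burkholder--Davis--Gundy
inequality bounds the required fourth moment by $C_\sigma\E N^2$.
\end{proof}

\begin{thm}[Sharp planar limits]\label{thm:sharp}
In either planar Eden model, almost surely, $P_t/t\to\kappa=2|K|$ and
$(V(t+h)-V(t))/t\to\kappa h$ for every $h>0$.
\end{thm}

\begin{proof}
Fix a rational $h>0$ and $\delta=1/m$ with $m$ a positive integer. Let $w$ be a
large integer and $s=\lceil w^{11/10}\rceil$. Constants written $C$ below do not
depend on $h$, $\delta$, or $w$.

\smallskip\noindent\textbf{Step 1: The conditional expectation is nearly
constant.}
By Proposition~\ref{prop:scales} and Borel--Cantelli, almost surely for all
large $u$,
\begin{equation}\label{eq:eventual}
 \#\partial B(u)\leq Cu,\qquad S_1(u)\leq Cu,\qquad s^2N_s(u)\leq Cu.
\end{equation}
Apply Lemma~\ref{lem:restart} with $G=s$, for which $\eta\leq w$. With
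$C_2=C_1+2$ and $u$ large,
\begin{align*}
 v_{B(u)}(s+C_1w)-v_{B(u)}(s-C_1w)
 &\leq V(u+s+C_2w)-V(u+s-C_2w)+2s^2N_s(u)\\
 &\leq Cwu.
\end{align*}
Lemma~\ref{lem:slow} holds for every initial set, so we may take $A=B(u)$. For
all large $u$, it gives
\begin{equation}\label{eq:flat}
 \sup_{s\leq\sigma\leq s+h}\big|F^{B(u)}(\sigma)-F^{B(u)}(s)\big|
 \leq\frac{C(1+h)u}{\sqrt{\log w}}.
\end{equation}

\smallskip\noindent\textbf{Step 2: Balancing volume and perimeter.}
Fix $\sigma,\eps>0$. The event $\{\#\partial B(u)\leq Cu\}$ is determined at
time $u$. The Markov property and Lemma~\ref{lem:fourth} give
\[
 \pr\Big(\#\partial B(u)\leq Cu,\
 \big|\Psi(B(u+\sigma))-\E[\Psi(B(u+\sigma))\mid B(u)]\big|>\eps u\Big)
 \leq\frac{C_{\sigma,\eps}}{u^2}.
\]
This is summable over positive $u\in\delta\Z$. By~\eqref{eq:eventual}, the
deviations are almost surely $o(u)$ along this grid.

Use this with $\sigma=s$ and $\sigma=s+h$. The expected volume grows at a rate
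equal to the expected perimeter. So for $t=u+s\in\delta\Z$,
\[
 P_t=F^{B(u)}(s)+o(t),\qquad
 V(t+h)-V(t)=\int_s^{s+h}F^{B(u)}(\sigma)\,d\sigma+o(t).
\]
Together with~\eqref{eq:flat}, this yields
\[
 \limsup_{t\to\infty,\ t\in\delta\Z}\frac{|S_h(t)-P_t|}t
 \leq\frac{C(1+h)}{\sqrt{\log w}}.
\]
Let $w\to\infty$ through the integers. Almost surely, simultaneously for all the
countably many choices of $h$ and $\delta$,
\begin{equation}\label{eq:balance}
 S_h(t)-P_t=o(t)\qquad\text{along }\delta\Z.
\end{equation}

\smallskip\noindent\textbf{Step 3: Identification and interpolation.}
For $h\geq1$, the shell estimate~\eqref{eq:shell} gives
$\limsup_t|S_h(t)/t-\kappa|\leq Ch^{-1/21}$. Letting $h\to\infty$
in~\eqref{eq:balance} shows that $P_t/t\to\kappa$ along every grid $\delta\Z$.
A second use of~\eqref{eq:balance} gives $S_h(t)/t\to\kappa$ along every grid,
for every rational $h>0$.

If $t\in\delta\Z$ and $t\leq t'\leq t+\delta$, then
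\[
 |P_{t'}-P_t|\leq4\big(V(t+\delta)-V(t)\big)=(4\kappa\delta+o(1))t.
\]
Letting $\delta\to0$ proves the first limit over all real times. For the second,
approximate $(t,t+h]$ from inside and outside by unions of grid intervals. Each
grid interval contributes $(\kappa\delta+o(1))t$, and we again let $\delta\to0$.
\end{proof}

\begin{cor}[Eden clusters and their topology]\label{cor:topology}
Let $d\geq2$. Let $A_n$ be the state of either Eden model, started from the
origin, when it has $n$ sites.
\begin{enumerate}[label=\textup{\alph*)},leftmargin=2em]
\item Almost surely, $cn^{(d-1)/d}\leq\per(A_n)\leq Cn^{(d-1)/d}$ for all large
$n$. If $d=2$, then $\per(A_n)/\sqrt n\to2\sqrt{|K|}$ almost surely.
\item In the site model, regard $A_n$ as a union of closed unit cubes. For
$1\leq i\leq d-1$, its Betti number $\beta_i$ lies between $cn^{(d-1)/d}$ and
$Cn^{(d-1)/d}$ with probability tending to one.
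\item In the bond model with nonconstant weights, the number of bounded
components of $\Z^d\setminus B(t)$ is almost surely of order $t^{d-1}$ for all
large $t$.
\end{enumerate}
\end{cor}

\begin{proof}
Write $A_n=B(t_n)$, where $t_n$ is the time at which the volume reaches $n$.
Then $t_n\to\infty$ and $n=V(t_n)\sim|K|t_n^d$, so Theorem~\ref{thm:main} gives
part~a).

The main theorem of~\cite{MRS} states that
$cn^{(d-1)/d}\leq\beta_i\leq C\per(A_n)$ with probability tending to one. With
part~a), this gives part~b).

For nonconstant weights with $\pr(\tau=0)<p_c(d)$, Damron, Gold, Lam, and
Shen~\cite{DGLS} prove that almost surely there are at least $ct^{d-1}$ bounded
components for all large $t$. Each component contains the outer endpoint of an
edge of $\partial B(t)$. Theorem~\ref{thm:main} therefore supplies the matching
upper bound.
\end{proof}

\begin{thebibliography}{DGLS24}

\bibitem[ADH17]{ADH}
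A.~Auffinger, M.~Damron, and J.~Hanson.
\emph{50 Years of First-Passage Percolation}.
University Lecture Series 68, American Mathematical Society, 2017.

\bibitem[Ale97]{Alexander}
K.~S.~Alexander.
Approximation of subadditive functions and convergence rates in limiting-shape
results. \emph{Ann. Probab.}, 25:30--55, 1997.

\bibitem[Bou15]{Bouch}
G.~Bouch.
The expected perimeter in Eden and related growth processes.
\emph{J. Math. Phys.}, 56, 2015.

\bibitem[Dey26]{Dey}
P.~S.~Dey.
Persistent hubs and sharp asymptotics in eigenvector preferential attachment
trees. arXiv:2610.37156, 2026.

\bibitem[DGLS24]{DGLS}
M.~Damron, J.~Gold, W.-K.~Lam, and X.~Shen.
On the number and size of holes in the growing ball of first-passage
percolation. \emph{Trans. Amer. Math. Soc.}, 377, 2024.

\bibitem[DHL18]{DHL}
M.~Damron, J.~Hanson, and W.-K.~Lam.
The size of the boundary in first-passage percolation.
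\emph{Ann. Appl. Probab.}, 28:3184--3214, 2018.

\bibitem[DHS14]{DHS}
M.~Damron, J.~Hanson, and P.~Sosoe.
Subdiffusive concentration in first-passage percolation.
\emph{Electron. J. Probab.}, 19, no.~109, 2014.

\bibitem[Ede61]{Eden}
M.~Eden.
A two-dimensional growth process.
In \emph{Proc. Fourth Berkeley Symp. Math. Statist. Probab.}, vol.~IV,
223--239, 1961.

\bibitem[Kes93]{Kesten}
H.~Kesten.
On the speed of convergence in first-passage percolation.
\emph{Ann. Appl. Probab.}, 3:296--338, 1993.

\bibitem[Kne51]{Kneser}
M.~Kneser.
\"Uber den Rand von Parallelk\"orpern.
\emph{Math. Nachr.}, 5:241--251, 1951.

\bibitem[Mou95]{Mountford}
T.~S.~Mountford.
A coupling of infinite particle systems.
\emph{J. Math. Kyoto Univ.}, 35:43--52, 1995.

\bibitem[MRS23]{MRS}
F.~Manin, \'E.~Rold\'an, and B.~Schweinhart.
Topology and local geometry of the Eden model.
\emph{Discrete Comput. Geom.}, 69:771--799, 2023.

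\bibitem[NP95]{NP}
C.~M.~Newman and M.~S.~T.~Piza.
Divergence of shape fluctuations in two dimensions.
\emph{Ann. Probab.}, 23:977--1005, 1995.

\bibitem[Ope26]{OpenAI}
OpenAI.
Strict convexity and differentiability of the planar exponential first-passage
limit shape. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[PP94]{PP}
R.~Pemantle and Y.~Peres.
Planar first-passage percolation times are not tight.
In \emph{Probability and Phase Transition}, 261--264. Kluwer, 1994.

\bibitem[Ric73]{Richardson}
D.~Richardson.
Random growth in a tessellation.
\emph{Proc. Cambridge Philos. Soc.}, 74:515--528, 1973.

\bibitem[RV96]{RV}
A.~F.~Ram\'irez and S.~R.~S.~Varadhan.
Relative entropy and mixing properties of interacting particle systems.
\emph{J. Math. Kyoto Univ.}, 36:869--875, 1996.

\bibitem[Tes18]{Tessera}
R.~Tessera.
Speed of convergence in first passage percolation and geodesicity of the average
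distance. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 54:569--586, 2018.

\end{thebibliography}
\end{document}
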